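\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\col}{col}

\begin{document}
\title[Yau's conjecture on the geometric genus]{The Tangent Cone and
Yau's Conjecture on the Geometric Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32S25; Secondary: 14B05, 14F10, 14F18}
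\keywords{Milnor number, geometric genus, tangent cone, adjoint ideal.}

\begin{abstract}
The Milnor number of an isolated hypersurface singularity is written as the
weight of its adjoint filtration plus a nonnegative correction. From a lower
bound for the correction, and a direct computation for surfaces, we obtain
Yau's inequality
$\mu-(\nu-1)^{n+1}\geq (n+1)!\,\big(p_g-\binom{\nu}{n+1}\big)$
in every dimension $n\geq2$. No homogeneity or nondegeneracy is assumed.
Equality holds exactly when the projectivized tangent cone is smooth.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of results}
We fix the following data, where $N=n+1\geq 2$.
\begin{enumerate}
\item A germ $f:(\C^N,0)\to(\C,0)$ with an isolated critical point. By finite
determinacy we take $f$ to be a polynomial. We put $Z=\{f=0\}$, and
$R=\C[[x_1,\dots,x_N]]$ has maximal ideal $\m$.
\item The Milnor number $\mu$, the geometric genus $p_g$ and the multiplicity
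$\nu\geq2$ of $Z$. The initial form $f_\nu$ of $f$ defines the projectivized
tangent cone $\cC\subset\PP^n$, regarded as a scheme.
\item A log resolution $\pi:Y\to(\C^N,0)$ of $Z$ which begins by blowing up
the origin. The first exceptional divisor is $E_0$, and all other exceptional
divisors $E_i$ lie over the singular locus of $\cC$.
\end{enumerate}
Let $v_i$ be the order of vanishing along $E_i$. We write
$\m\cO_Y=\cO_Y(-M)$ and
\[
\pi^*Z=\widetilde Z+\sum d_iE_i,\qquad K_Y=\sum(a_i-1)E_i,\qquad
M=\sum m_iE_i .
\]
Below $\col$ is the colength of an ideal, and $B_N$ is the density of a sum of
$N$ independent random variables, each uniform on $[0,1]$.

\begin{definition}(The adjoint filtration and its weight)
For $g\in R$ and $t\in\mathbb R$ let
\[
\tau(g)=\min_i\frac{v_i(g)+a_i-d_i}{m_i},\qquad
\A_t=\{g:\tau(g)>t\},\qquad q(t)=\col\A_t .
\]
The \emph{weight} and the \emph{correction} of $f$ are
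\[
F(f)=N!\int_0^Nq(u-1)B_N(u)\,du,\qquad \psi(f)=\mu-F(f).
\]
\end{definition}

The ideal $\A_0$ is the adjoint ideal of $Z$, and $q(0)=p_g$. We first
determine the sign of the correction.

\begin{theorem}\label{sign}
One has $\psi(f)\geq0$. If $\cC$ is reduced and $p_g>\binom{\nu}{N}$, then
$\psi(f)>0$.
\end{theorem}

A quantitative form of Theorem \ref{sign} leads to our main result.

\begin{theorem}\label{main}\emph{(Yau's inequality)}
Every isolated hypersurface singularity of dimension $n\geq2$ satisfies
\begin{equation}\label{yau}
\mu-(\nu-1)^{n+1}\ \geq\ (n+1)!\,p_g-\nu(\nu-1)\cdots(\nu-n).
\end{equation}
Equality holds if and only if $\cC$ is smooth, that is, if and only if $f$ is
semihomogeneous.
\end{theorem}

\begin{corollary}\label{cone}
Let $n\geq2$. The germ $Z$ is isomorphic to the cone over a smooth projective
hypersurface if and only if its Milnor and Tjurina numbers agree and
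\eqref{yau} is an equality.
\end{corollary}

\begin{remark}
Since $\nu(\nu-2)<(\nu-1)^2$, the theorem contains the inequality
$(n+1)!\,p_g<\mu$ conjectured by Durfee and K.~Saito. Beyond that, it
gives the exact minimum of $\mu-(n+1)!\,p_g$ for each dimension and
multiplicity, and identifies all germs which attain it.
\end{remark}

\begin{remark}
The proof has a parallel in the work of Paul and Tian \cite{PT}. They compare two
metrics on a relative canonical bundle. For hypersurfaces of degree $\nu$ the
logarithm of the ratio is, up to normalization,
\begin{equation}\label{Psi}
\Psi=\log\frac{\sum_j|\partial_jf|^2}{\|x\|^{2(\nu-1)}} .
\end{equation}
Along a one parameter degeneration the slope of the K-energy is then an
algebraic weight plus a term coming from $\Psi$. This term has a sign, and it
detects singularities of the limit.

For us the limit is the tangent cone, and $\mu$ is the multiplicity of the
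ideal in the numerator of \eqref{Psi}. In Section \ref{surf} we compare the
two metrics directly. In higher dimension we deform the powers of this ideal
in a one parameter family, and compare leading coefficients of colengths. The sign of our correction
comes from a different source, namely reduction modulo $p$.
\end{remark}

\subsection{Background and Motivation}
To place \eqref{yau} in context we list the main earlier steps.
\smallskip

\noindent i) 1978. Durfee \cite{Du} conjectures $6p_g\leq\mu$ for surfaces.
\smallskip

\noindent ii) 1983. K.~Saito \cite{Sa2} asks whether $(n+1)!\,p_g<\mu$ for all
$n\geq2$.
\smallskip

\noindent iii) 1993. Xu and Yau \cite{XY} prove \eqref{yau}, with its case of
equality, for weighted homogeneous surfaces.
\smallskip

\noindent iv) 1995. Yau proposes \eqref{yau} in all dimensions. The conjecture
is most often stated for weighted homogeneous $f$. There it is a question
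about lattice points in simplices, and it has been verified in low dimensions
(see \cite{CLYZ}).
\smallskip

\noindent v) 2006. Yau and Zhang \cite{YZ} prove $(n+1)!\,p_g\leq\mu$ for
weighted homogeneous $f$.
\smallskip

\noindent vi) 2017. Kerner and N\'emethi \cite{KeN} treat nondegenerate germs
with large Newton diagram. For surfaces, Durfee's inequality is obtained by
Koll\'ar and N\'emethi \cite{KoN} when the intersection form of the resolution
is unimodular, and by Enokizono \cite{En} when the exceptional set has
nonnegative Euler number.
\smallskip

\noindent vii) 2024--2026. Eriksson and Freixas i Montplet \cite{EF1,EF2}
relate these conjectures to the asymptotics of analytic torsion.

\section{The adjoint filtration}
Choose a number $\lambda\in\C$ and a linear change of coordinates such that
$\lambda$ and the entries of the matrix are algebraically independent over a
finitely generated field of definition of $f$ and $\pi$. We work in the new
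coordinates. In particular $v_i(x_j)=m_i$ for all $i,j$.

Let $H=\{x_1=0\}$. For $0\leq l\leq n-1$ let $f^{(l)}$ be the restriction of
$f$ to $x_1=\dots=x_l=0$. It has an isolated singularity of multiplicity
$\nu$. The strict transform of this subspace in $Y$ is a log resolution for
$f^{(l)}$, and we use it to define $\A^{(l)}_t$ and $q_l(t)$. A prime refers
to $l=1$. Put
\[
e_l=\mu(f^{(l)})-(\nu-1)^{N-l},\qquad
\delta_l(t)=q_l(t)-\binom{\nu+\fl t}{N-l}\quad(t\geq-1).
\]
We omit the index $l=0$, and $t^-$ stands for $t-\epsilon$ with $\epsilon>0$
small. Inequality \eqref{yau} reads
\[
e\geq N!\,\delta(0).
\]
By the local B\'ezout inequality $e_l\geq0$, with equality if and only if the
projectivized tangent cone of $f^{(l)}$ is smooth.

Let $\jj$ be the Jacobian ideal of $f$. We use the following results of
Teissier \cite{Te1,Te2}. The function $f$ is integral over $\m\jj$. No branch
of the polar curve $\Gamma=\{\partial_2f=\dots=\partial_Nf=0\}$ is tangent to
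$H$, and
\begin{equation}\label{teissier}
\Gamma\cdot H=\mu',\qquad \Gamma\cdot Z=\mu+\mu' .
\end{equation}

\subsection{Hyperplane sections}
\begin{lemma}\label{basic}\
\begin{enumerate}
\item $(\A_t:x_j)=\A_{t-1}$ and $q(t)-q(t-1)=\col(\A_t|_H)$. For $t\geq0$ one
has $0\leq\delta(t-1)\leq\delta(t)$, and $\delta$ is nondecreasing on $[0,1)$.
\item For $0\leq s<1$ the residue gives
$R/\A_s\cong\omega_Z/\pi_*\omega_{\widetilde Z}(-\fl{sM})$.
\item If $N\geq3$, then $\A_{t+1}|_H=\A'_t$ for $t\geq0$ and for $t=0^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from $\tau(x_jg)=\tau(g)+1$ and from the inclusion
$\A_t\subset\m^{\nu-n+\fl t}$, which is the condition imposed by $E_0$. Here
$\m^j=R$ for $j\leq0$.

Let $\mathcal F=\cO_Y(\widetilde Z-\fl{tM})$. The sections of
$\omega_Y\otimes\mathcal F$ are the forms $g\,dx/f$ with $g\in\A_t$. Consider
\[
0\to\omega_Y(-\fl{tM})\to\omega_Y\otimes\mathcal F\to
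\omega_{\widetilde Z}(-\fl{tM})\to0 .
\]
For $t\geq0$ the outer terms have no higher direct images, by the relative
Kawamata--Viehweg theorem \cite[Ch.~9]{Laz}. Since $a_i\geq Nm_i$ we have
$f\in\A_s$, and (2) follows.

We also obtain $R^1\pi_*(\omega_Y\otimes\mathcal F)=0$ for $t\geq0$. The same
vanishing holds for $t=0^-$, because then
$\mathcal F\cong\cO_Y(-\fl{(1-\epsilon)\pi^*Z})$. Let $\widetilde H=\pi^*H-M$.
It follows that every section of $\omega_{\widetilde H}\otimes\mathcal F$
lifts to $\omega_Y(\widetilde H)\otimes\mathcal F$. The sections of the latter
sheaf are the forms $g\,dx/(x_1f)$ with $g\in\A_{t+1}$. This is (3).
\end{proof}

For $N\geq 3$ put $\rho=\delta_1(1^-)$. Let $0\leq s<1$ and $0\leq j\leq n-1$.
Iterating the lemma, and using $\A_s|_H\supset\A'_{0^-}$, we get
\begin{equation}\label{expand}
\delta(s+j)=\sum_l\binom jl\delta_l(s),\qquad
\col(\A_s|_H)\leq\binom{\nu-1}{n}+\rho .
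\end{equation}
We also need to count generators. Put
$\varepsilon=\col\big(\m\A^{(n-1)}_{0^-}\big)-\binom\nu2$. This is an
invariant of the plane curve $f^{(n-1)}$.

\begin{lemma}\label{gens}\
\begin{enumerate}
\item If $e_{n-1}=0$ then $\varepsilon=0$. If $e_{n-1}>0$ then
$\varepsilon\leq e_{n-1}+1$ and $\delta_{n-1}(1^-)>0$.
\item If $n\geq3$ and $0\leq s<1$, then
$\col(\m\A'_{n-3+s})\leq q_1(n-2+s)-\delta_{n-1}(s)+\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) we drop the index $n-1$. Let the curve have $r$ branches. Lemma
\ref{basic}(2) and Milnor's formula $\mu=2q(0)-r+1$ give
\[
\delta(1^-)=\delta(0)+\nu-r,\qquad e=2\delta(0)+\nu-r .
\]
So $\delta(0^-)\leq\delta(1^-)\leq e$, and $\delta(1^-)>0$ if $e>0$. If $e=0$
then $\A_{0^-}=\m^{\nu-2}$ and $\varepsilon=0$. In general $\A_{0^-}$ contains
the partial derivatives of the equation. It therefore has order at most
$\nu-1$, and so at most $\nu$ minimal generators. Hence
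$\varepsilon\leq\delta(0^-)+1$.

For (2) let $\beta_l=\dim\A^{(l)}_{t}/\m\A^{(l)}_{t-1}$, where $t=n-1-l+s$.
By Lemma \ref{basic}(1) this quotient does not change when both ideals are
restricted to the next hyperplane. By Lemma \ref{basic}(3),
\[
\beta_1=\dots=\beta_{n-2}\leq\dim\A^{(n-1)}_s/\m\A^{(n-1)}_{0^-}
=\varepsilon-\delta_{n-1}(s).\qedhere
\]
\end{proof}

\subsection{Fractional jumps}
The next proof combines two classical devices, the Hodge theory of a cyclic
cover (compare \cite{St}) and L\^e's carrousel \cite{Le}.

\begin{lemma}\label{mono}
Let $n\geq2$, and let $w\geq0$ be a function on $(0,1)$ with
$w(s)+w(1-s)\leq2$. Then
\[
\sum_{0<s<1}w(s)\big(\delta(s)-\delta(s^-)\big)\leq e-(\nu-1)e_1 .
\]
\end{lemma}
\begin{proof}
Let $L$ be the Milnor fiber of $x_1$ on $Z$. It is a bouquet of spheres of
dimension $n-1$. Let $h(s)$ be the multiplicity of $\exp(2\pi i s)$ as an
eigenvalue of the monodromy on $H^{n-1}(L)$. Then $h(s)=h(1-s)$. Since
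$e-(\nu-1)e_1=\mu-(\nu-1)\mu'$, it suffices to prove
\begin{equation}\label{two}
\delta(s)-\delta(s^-)\leq h(s),\qquad
\sum_{0<s<1}h(s)\leq\mu-(\nu-1)\mu' .
\end{equation}

Jumps occur only at rational numbers $s=j/b$. Let $Z_b\to Z$ be the cover
$z^b=x_1$. It has an isolated singularity. Choose a resolution $Y_b$
dominating $\widetilde Z$, with simple normal crossing exceptional divisor
$D$. Let $\Omega$ be the residue of $dx/f$. For $g\in\A_{s^-}$ the form
$z^{-j}g\,\Omega$ is holomorphic on $Z_b\setminus0$ and has at most
logarithmic poles along $D$. By Lemma \ref{basic}(2) it is square integrable,
that is, holomorphic on $Y_b$, exactly when $g\in\A_s$.

If $g\notin\A_s$, the form thus has a nonzero residue in
$H^0(\omega_D)=H^{n-1}(\cO_D)^*$. The map $H^{n-1}(D,\C)\to H^{n-1}(\cO_D)$ is
onto \cite{St}. So the class of the form in $H^n(Z_b\setminus0)$ has nonzero
image in $H^{n+1}_D(Y_b)=H^{n-1}(D,\C)^*$. All these classes lie in the
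eigenspace of one nontrivial character of the deck group. This eigenspace is
the $n$th cohomology of $Z\setminus H$ with coefficients in a rank one local
system of monodromy $\exp(\pm2\pi is)$. By the Wang sequence its dimension is
at most $h(s)$. This proves the first inequality in \eqref{two}.

For the second, work in a Milnor ball, and let $X_t=\{x_1=t,\ |f|\leq\eta\}$
with $0<|t|\ll\eta$. This set is contractible, so $H_n(X_t,L)=H_{n-1}(L)$. Put
$f_t(y)=t^{-\nu}f(t,ty)$. This function is holomorphic at $t=0$, and
$f_0(y)=f_\nu(1,y)$.

The critical points of $f$ on $X_t$ are the $\mu'$ points $(t,ty(t))$ of
$\Gamma$, counted with multiplicity. Each $y(t)$ converges as $t\to0$, since
$\Gamma$ is not tangent to $H$. The derivative of $f_t(y(t))$ is
$(\partial_tf_t)(y(t))$, which is bounded. So each critical value of $f$ is
either $O(t^{\nu+1})$ or of exact order $\nu$. By \eqref{teissier} the orders
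add up to $\mu+\mu'$. Hence there are at most $\mu-(\nu-1)\mu'$ critical
points of the first kind.

Let $X^0_t=X_t\cap\{|f|\leq c|t|^\nu\}$, with $c>0$ small. Then $H_n(X_t^0,L)$
has rank at most $\mu-(\nu-1)\mu'$. By the exact sequence of the triple it
remains to see that the monodromy is trivial on $H_n(X_t,X^0_t)$.

The critical points of the second kind converge to the critical points of
$f_0$ with nonzero value. These form the fiber over $[dx_1]$ of the gradient
map of $f_\nu$ on $\PP^n\setminus\cC$. They are finite in number, because
$x_1$ is general. By excision $H_n(X_t,X_t^0)$ is the direct sum of the local
groups of thimbles of $f_t$ near these points. The thimbles are transported
along paths which are fixed in the plane of $f/t^\nu$. The local groups form
local systems on the whole $t$-disc, including $t=0$. So their monodromy is
trivial.
\end{proof}

Taking $w=0$, for $f$ and its sections, gives $e\geq e_1\geq\dots\geq e_{n-1}$.

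\section{Algebraic potentials}
Let $\theta_i=x_i\partial_i$ for $1\leq i\leq n$, so that the last variable is
omitted. We define the ideals $\qq=(f,\theta_1f,\dots,\theta_nf)$ and
\begin{align*}
I_k&=\big(f^{k-\lambda}\partial^\alpha f^\lambda:\
\alpha\in\mathbb N^N,\ |\alpha|\leq k\big),\\
V_k&=\big(f^{k-\lambda}\theta^\alpha f^\lambda:\
\alpha\in\mathbb N^n,\ |\alpha|\leq k\big).
\end{align*}
The generators are polynomials in $x$ and $\lambda$. As $\lambda\to\infty$ the
potential
\[
\frac1k\log\sum_{|\alpha|\leq k}
\big|\lambda^{-k}f^{k-\lambda}\partial^\alpha f^\lambda\big|^2
\]
tends to $\Psi+(\nu-1)\log\|x\|^2+O(1)$. This degeneration ties $I_k$ to
$\mu$. The colength of $I_k$ may jump modulo $p$. That of $V_k$ does not, and
we will use $V_k$ to control the reduction of $I_k$.

Let $\Lambda\subset\PP^n\times\PP^{n\vee}$ be the set of limits of
$([z],[df(z)])$ as $z\to0$ in $Z$. It has dimension at most $n-1$. The group
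$GL_N$ has two orbits on $\PP^n\times\PP^{n\vee}$, of dimensions $2n$ and
$2n-1$. The locus $x_1\xi_1=\dots=x_n\xi_n=0$ meets them in dimensions $n$ and
$n-1$. Since our coordinates are general, Kleiman's transversality theorem
gives
\begin{equation}\label{kleiman}
\Lambda\cap\{x_1\xi_1=\dots=x_n\xi_n=0\}=\emptyset .
\end{equation}
In particular $\qq$ has finite colength.

\begin{lemma}\label{flat}
Over any field, suppose that $\col\qq<\infty$ and that
$\lambda(\lambda-1)\cdots(\lambda-k+1)\neq0$. Then $(V_k:f)=V_{k-1}$ and
\[
\col V_k=\binom{k+n}{N}\col\qq=\col\qq^k .
\]
\end{lemma}
\begin{proof}
The generators with $|\alpha|<k$ generate $fV_{k-1}$. Those with $|\alpha|=k$
are congruent modulo $f$ to nonzero multiples of the monomials
$(\theta f)^\alpha$. Suppose that
$u=f^{k-\lambda}\sum_{|\alpha|=k}g_\alpha\theta^\alpha f^\lambda$ lies in
$(f)$. The $\theta_if$ form a regular sequence modulo $f$. So the form
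$\sum g_\alpha\xi^\alpha$ lies in the ideal generated by the elements $f\xi_i$
and $(\theta_if)\xi_j-(\theta_jf)\xi_i$. These are the symbols of
\[
f\theta_i-\lambda(\theta_if),\qquad(\theta_if)\theta_j-(\theta_jf)\theta_i ,
\]
and these operators kill $f^\lambda$. We may therefore lower the order of the
operator defining $u$, so $u\in fV_{k-1}$. Consequently
\[
\col V_k-\col V_{k-1}=\col\big((f)+(\theta_1f,\dots,\theta_nf)^k\big)
=\binom{k+n-1}{n}\col\qq .
\]
Now sum over $k$.
\end{proof}

We shall need one result on $\mathcal D$-modules.
\smallskip

\noindent\textbf{Theorem} (Ginzburg \cite[Appendix A]{Gi}; see also \cite{WZ}).
\emph{Let $D$ be a smooth divisor in a smooth variety $X$, let
$j:X\setminus D\to X$ be the inclusion, and let $\mathcal M$ be a regular
holonomic $\mathcal D$-module on $X\setminus D$. Let $\cL\subset
j_*\mathcal M$ be a coherent $\mathcal D_X(\log D)$-submodule which restricts
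to $\mathcal M$. Then the characteristic variety of $\cL$ in the logarithmic
cotangent bundle is the closure of the characteristic variety of
$\mathcal M$.}

\begin{proposition}\label{pot}
There is a constant $C$ such that for all $k$:
\begin{enumerate}
\item $\m^{k+C}I_k\subset V_k$.
\item $\col I_k\leq\mu\binom{k+n}{N}$.
\item If $n\geq2$, then $\col(I_k+(\ell))\geq\mu'k^n/n!-O(k^{n-1})$, uniformly
over all linear forms $\ell$ with coefficients in any extension field.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $U$ be an affine neighborhood of $0$ in which $\qq$ has no other zero,
and let $X$ be its blow up at $0$. Apply Ginzburg's theorem to
$\cL=\mathcal D_X(\log E_0)f^\lambda$. On $U\setminus0$ this is the regular
holonomic module $\cO[1/f]f^\lambda$. Its characteristic variety there is the
union of the zero section and the conormal bundle of $Z\setminus 0$.

Where $x_j$ generates $\m\cO_X$, the fields
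$x_j\partial_1,\dots,x_j\partial_N$ are a frame of the logarithmic tangent
bundle. So over $E_0$ the projectivized characteristic variety of $\cL$ is
$\Lambda$. By \eqref{kleiman} and the choice of $U$, the symbols of
$\theta_1,\dots,\theta_n$ have no common zero on the characteristic variety
outside the zero section. Hence $\operatorname{gr}\cL$ is coherent over the
polynomial algebra on these symbols. Since $X\to U$ is proper, it follows that
$H^0(X,\cL)$ is finitely generated over the ring of operators
$\cO(U)\langle\theta_1,\dots,\theta_n\rangle$.

The generators lie in $\cO(U)f^{\lambda-c}$ for some $c$. Choose $C$ with
$\m^C\subset V_c$. Because $x^\beta\theta_i=(\theta_i-\beta_i)x^\beta$, we get
\[
\m^CH^0(X,\cL)\subset\bigcup_jV_jf^{\lambda-j}.
\]
For $|\beta|\geq|\alpha|$ the operator $x^\beta\partial^\alpha$ is logarithmic
along $E_0$. So $\m^{k+C}I_kf^{\lambda-k}$ lies in the same union. Since
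$(V_j:f^{j-k})=V_k$ for $j\geq k$, this proves (1).

(2) Divide the generators with $|\alpha|=k$ by $\lambda^k$. They become
polynomials in $1/\lambda$ whose constant terms generate $\jj^k$. Colength is
upper semicontinuous and $\lambda$ is generic. So
$\col I_k\leq\col\jj^k=\mu\binom{k+n}{N}$.

(3) The ideal $I_k$ does not depend on the linear coordinates, and $x_1$ is
generic over its field of definition. So the colength is smallest for
$\ell=x_1$. We have $V_k|_H=V'_k$, formed with $\theta_2,\dots,\theta_n$. By
(1), $I_k|_H\subset(V'_k:x_2^{k+C})$.

Letting $\lambda\to\infty$ as in (2) gives
$\col(V'_k+(x_2^{k+C}))\leq\col(\qq'^k+(x_2^{k+C}))$. Also
$\col V'_k=\col\qq'^k$ by Lemma \ref{flat}. Subtracting,
\[
\col(V'_k:x_2^{k+C})\geq\col(\qq'^k:x_2^{k+C}).
\]
Every Rees valuation $v$ of $\jj'$ satisfies $v(x_2)=v(\m)\leq v(\jj')$ and
$v(\qq')\geq v(\m)+v(\jj')$. So the ideal on the right lies in the integral
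closure of $\jj'^{\,k-C}$, which has colength $\mu'k^n/n!+O(k^{n-1})$.
\end{proof}

\section{The correction term}
\subsection{Proof of Theorem \ref{sign}}\label{modp}
Our use of the Cartier operator goes back to the comparison of multiplier
ideals with test ideals \cite{HY,BMS}.

Choose a general point on each $E_i$, with coordinates $y$ such that
$E_i=\{y_1=0\}$. There $x_j$, $f$ and the Jacobian of $\pi$ are units times
$y_1^{m_i}$, $y_1^{d_i}$ and $y_1^{a_i-1}$. Let $A\subset\C$ be a finitely
generated ring over which these expansions are defined, with $\lambda$
transcendental over $A$. After localizing $A$ we may assume that
\begin{itemize}
\item the units remain units over $A$;
\item $\qq$ contains a power of $(x)$ in $A[[x]]$;
\item the finitely many ideals $\qq$, $\A_t$, $\A_t|_H$, $(\m\A_t)|_H$ with
$|t|\leq N+1$ have the same colength over all residue fields of $A$.
\end{itemize}

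Take a closed point of $\operatorname{Spec}A$ of large characteristic $p$, and
put $k=p-1$. Choose a discrete valuation ring $O\supset A[\lambda]$, with
algebraically closed residue field $\Bbbk$, centered at this point and at
$\lambda=-1$. Let $\bar V\subset\Bbbk[[x]]$ be the reduction of $V_k$. It is
generated by the $\theta^\alpha f^{p-1}$ with $|\alpha|\leq k$. Let $\bar I$
be the reduction of the saturation of $I_k$ in $O[[x]]$, that is, its flat
limit.

The ideal $V_k$ of $O[[x]]$ contains a power of $\qq$, so $O[[x]]/V_k$ is
finite over $O$. It is free, because its two fibers have the same dimension by
Lemma \ref{flat}. Thus Proposition \ref{pot} specializes to
\begin{gather}
\m^{k+C}\bar I\subset\bar V,\qquad
\col\bar I\leq\mu\,p^N/N!+O(p^n),\label{spec1}\\
\col(\bar I+(\ell))\geq\mu'p^n/n!-O(p^{n-1})\quad
\text{for all $\ell$, if $n\geq2$.}\label{spec2}
\end{gather}

Write $u\in\Bbbk[[x]]$ as $u=\sum g_\gamma^px^\gamma$, with
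$\gamma\in\{0,\dots,p-1\}^N$, and define
\[
\tau_p(u)=\min_\gamma\big(\tau(g_\gamma)+|\gamma|/p\big).
\]
Then $\tau_p(x_ju)=\tau_p(u)+1/p$ and $\tau_p(\theta_ju)\geq\tau_p(u)$. The
superlevel sets of $\tau_p$ are therefore ideals stable under the $\theta_j$.

The form $g_\gamma\,dx$ is the image of $u\prod_jx_j^{p-1-\gamma_j}dx$ under
the Cartier operator. Compute this operator in the coordinates $y$, with the
frame $y_1^{-1}dy$. The order in $y_1$ of the image is at least $1/p$ times
that of the original form. So
\[
p\,(v_i(g_\gamma)+a_i)\geq v_i(u)+\big(N(p-1)-|\gamma|\big)m_i+a_i .
\]
For $u=f^{p-1}$ this says that $\tau_p(f^{p-1})\geq N-O(1/p)$. The same bound
then holds on $\bar V$. By \eqref{spec1} there is a constant $c>0$,
independent of $p$, such that
\[
\bar I\subset T:=\{u:\tau_p(u)>n-c/p\}.
\]
The colength of $T$ is a Riemann sum. Since $B_N(u)=B_N(N-u)$,
\[
\col T=\sum_\gamma q\Big(n-\frac{|\gamma|+c}{p}\Big)
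=F(f)\frac{p^N}{N!}+o(p^N).
\]
Comparison with \eqref{spec1} yields
\begin{equation}\label{gap}
\psi(f)\geq\limsup_{p\to\infty}\frac{N!}{p^N}\dim(T/\bar I)\geq0 .
\end{equation}

Suppose now that $\cC$ is reduced and $\delta(0)>0$. Choose
$g\in\m^{\nu-n}\setminus\A_0$ over $\Bbbk$. The minimum $\tau(g)\leq0$ is
attained on some $E_i\neq E_0$. We drop the index $i$.

The image of this divisor in $\PP^n$ has dimension at most $n-2$. So a product
of $n-1$ forms $d(x_r/x_l)$ restricts to zero on it, and hence is divisible by
$y_1$ as a logarithmic form. It follows that $\bigwedge_{r\neq j}dx_r$ is
$y_1^{nm+1}$ times a logarithmic form. Multiplying by $dh$ we find that
\begin{equation}\label{cost}
v(\partial_jh)\geq v(h)-a+nm+1\qquad\text{for all }h .
\end{equation}
Hence $v\geq k(d-a+nm+1)$ on $I_k$, and therefore on $\bar I$.

On the other hand $u=g^px_1^{\lceil p(n-\tau(g))\rceil}$ lies in $T$, and
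$v(u)\leq p(d-a+nm)+m$. Let $h\neq0$ be a polynomial of degree at most $p/2a$.
One of its derivatives of order $\deg h$ is a nonzero constant, so
$v(h)\leq p/2$ by \eqref{cost}. For large $p$ it follows that
$uh\notin\bar I$. Now \eqref{gap} gives $\psi(f)\geq(2\max_ia_i)^{-N}>0$.
\hfill$\Box$

\subsection{A lower bound from the hyperplane section}
The following is a linear form of Green's restriction theorem \cite{Gr}, and
the induction is his.

\begin{lemma}\label{green}
Let $G$ be a finitely generated graded module over $\Bbbk[x_1,\dots,x_{n+1}]$,
generated in degree zero. For each $j\geq0$ and a general linear form $\ell$,
\[
(j+n)\dim(G/\ell G)_j\leq n\dim G_j .
\]
\end{lemma}
\begin{proof}
The cases $j=0$ and $n=0$ are clear. Let $h=\dim G_j$ and
$h'=\dim(G/\ell G)_j$. Take a second general form $\ell'$, and apply induction
to the outer terms of the exact sequence
$\ell G/\ell\ell'G\to G/\ell'G\to G/(\ell,\ell')G$. We obtain
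$(j+n-1)h'\leq n(h-h')+(n-1)h'$, which is the claim.
\end{proof}

For $0\leq t<n$ define
\[
\kappa(t)=\begin{cases}\col(\A_t|_H)&t<n-1,\\
\col\big((\m\A_{t-1})|_H\big)&t\geq n-1,\end{cases}
\qquad\Theta=\mu'-n!\int_0^n\kappa(t)B_n(t)\,dt .
\]

\begin{proposition}\label{lower}
If $n\geq2$, then $\psi(f)\geq\frac Nn\,\Theta$.
\end{proposition}
\begin{proof}
Keep the notation of \S\ref{modp}. Let $T_1=\{\tau_p>n-1-c/p\}$ and
$W=\m^pT_1\subset T$. Put $Q=(T_1+\bar I)/\bar I$, and apply Lemma \ref{green}
to $\operatorname{gr}_\m Q$ in all degrees $j\geq p$. For general $\ell$,
\begin{align*}
\dim(T/\bar I)\geq\dim\m^pQ&\geq\frac pn\dim\big(\m^pQ/\ell\m^{p-1}Q\big)\\
&\geq\frac pn\Big(\col(\bar I+(\ell))-\col(W+(\ell))\Big).
\end{align*}
The last step uses the surjection onto
$(W+\bar I+(\ell))/(\bar I+(\ell))$. By semicontinuity
$\col(W+(\ell))\leq\col(W|_H)$.

Let $\gamma_1=0$ and $t=n-(|\gamma|+c)/p$. If $|\gamma|\geq p$, then $W$
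contains $g^px^\gamma$ for all $g\in\A_t$. If $|\gamma|<p$, it contains
$g^px^\gamma$ for all $g\in\m\A_{t-1}$. Therefore
\[
\col(W|_H)\leq p^n\int_0^n\kappa(t)B_n(t)\,dt+o(p^n).
\]
Combine this with \eqref{spec2} and \eqref{gap}.
\end{proof}

\subsection{The lower bound implies Theorem \ref{main} for $n\geq3$}\label{high}
Two cases are immediate in every dimension. If $\cC$ is smooth, then $E_0$ is
the only exceptional divisor, and $e=\delta(0)=0$. If $\cC$ is singular and
$\delta(0)=0$, then $e>0$. So we assume that $\delta(0)>0$, and we must show
that $e>N!\,\delta(0)$.

For $0\leq s<1$ define
\[
P_{r,l}(s)=r!\sum_{j\geq1}\binom{j-1}{l}B_r(s+j).
\]
The numbers $r!\int_j^{j+1}B_r$ are the Eulerian numbers. They equal $1$ for
$j=0$ and $j=r-1$, and Worpitzky's identity states that
\[
r!\int_0^r\binom{\nu-1+\fl u}{r}B_r(u)\,du=(\nu-1)^r .
\]
By \eqref{expand} we have $\delta(s-1)\geq\delta(s)-\rho$. Inserting this and
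\eqref{expand} in the definition of the weight gives
\begin{equation}\label{F}
F(f)-(\nu-1)^N\geq N!\,\delta(0)-\rho+
\sum_{l=1}^{n-1}\int_0^1P_{N,l}\,\delta_l\,ds .
\end{equation}
We estimate $\kappa$ in the same way. On $[0,1)$ we use \eqref{expand}. On
$[1,n-1)$ we have $\kappa(t)=q_1(t-1)$. On $[n-1,n)$ we use Lemma
\ref{gens}(2), which removes the only occurrence of $\delta_{n-1}$. The result
is
\begin{equation}\label{Th}
\Theta\geq e_1-\rho-\varepsilon-
\sum_{l=1}^{n-2}\int_0^1P_{n,l-1}\,\delta_l\,ds .
\end{equation}

The recurrence $nB_N(u)=uB_n(u)+(N-u)B_n(u-1)$, together with
$(j-l)\binom{j-1}{l-1}=l\binom{j-1}{l}$, shows that for $l\geq1$
\[
P_{N,l}=\frac Nn\Big((n-l)P_{n,l}+(n-l-s)P_{n,l-1}\Big).
\]
Hence $P_{N,l}\geq P_{n,l-1}$ for $1\leq l\leq n-2$. Moreover
$P_{n,0}=n!-ns^{n-1}\geq3$, so
\[
P_{N,1}-P_{n,0}\geq3\Big(\frac Nn(n-1-s)-1\Big)\geq5-4s .
\]

Let $D(s)=\int_s^1(5-4u)\,du=3-5s+2s^2$, and let $w=\max(0,2-D)$. Then
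$w\leq2$ and $D(s)+D(1-s)\geq2$, so $w(s)+w(1-s)\leq2$. Let $\sigma_s$ be the
jump of $\delta_1$ at $s\in(0,1)$, so that $\rho=\delta_1(0)+\sum\sigma_s$.
Lemma \ref{mono}, applied to $f'$, gives
\begin{align*}
\int_0^1(5-4s)\delta_1\,ds-2\rho
&=\delta_1(0)+\sum\big(D(s)-2\big)\sigma_s\\
&\geq\delta_1(0)-e_1+(\nu-1)e_2 .
\end{align*}
Now add \eqref{F} and \eqref{Th}, and recall that $\mu=F(f)+\psi(f)$. We get
\begin{multline}\label{final}
e-N!\,\delta(0)\ \geq\ \big[\psi(f)-\Theta\big]
+\big[(\nu-1)e_2+\delta_1(0)-\varepsilon\big]\\
+\int_0^1P_{N,n-1}\,\delta_{n-1}\,ds .
\end{multline}

The first bracket is nonnegative, because
$\psi(f)\geq\max(0,\frac Nn\Theta)$. For the same reason it is positive
whenever $\psi(f)>0$. The integral is nonnegative. Finally, $e_{n-1}=0$ if and
only if a general line meets $\cC$ in $\nu$ distinct points, that is, if and
only if $\cC$ is reduced.
\smallskip

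\noindent\textbf{Case 1}: $\cC$ is reduced. Then $\varepsilon=0$, so the
second bracket is nonnegative. The first is positive by Theorem \ref{sign}.
\smallskip

\noindent\textbf{Case 2}: $\cC$ is not reduced. By Lemma \ref{gens}(1) the
integral is positive, and $\varepsilon\leq e_{n-1}+1\leq e_2+1$ with
$e_2\geq1$. If $\nu\geq3$, the second bracket is therefore nonnegative. If
$\nu=2$, note that $\A_0$ is a proper ideal, hence so is $\A'_0=\A_1|_H$. Thus
$\delta_1(0)=q_1(0)\geq1$, and the second bracket is again nonnegative.
\smallskip

In both cases the right side of \eqref{final} is positive. \hfill$\Box$

\section{Two volume forms on a surface}\label{surf}
\subsection{Proof of Theorem \ref{main} for $n=2$}
As in \S\ref{high} we may assume that $\delta(0)>0$, so that $\cC$ is
singular. We must show that
\[
\Xi:=2(\mu-6p_g-\nu+1)>0 .
\]

In this section $E=\bigcup E_i$ is the reduced exceptional curve of the
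minimal resolution $S_0$ of $Z$. The divisor $K$ of the residue form $\Omega$
on $S_0$ is supported on $E$, and $K\cdot E_i\geq0$. Let $S\to S_0$ be a
sequence of point blow ups such that $\m\cO_S=\cO_S(-M)$ and
$\jj\cO_S=\cO_S(-G)$. We identify divisors on $S_0$ with their pullbacks to
$S$, and a subscript $0$ denotes push forward to $S_0$. Put
\[
\Phi=G+K-M .
\]
Since $\partial_3f\cdot\Omega=\pm dx_1\wedge dx_2$, the divisor $\Phi+M$
measures the vanishing of the Euclidean volume form of $Z$ against a smooth
volume form on $S_0$.

By \eqref{teissier}, for $f$ and for $f'$,
\[
-G^2=\mu+\mu',\qquad-G\cdot M=\mu'+\nu-1,\qquad-M^2=\nu .
\]
Thus $\mu=\mu'+\nu-2-(\Phi-K)^2$. Laufer's formula \cite{La} states that
$\mu=12p_g+K^2+\chi(E)-1$, where $\chi$ is the topological Euler
characteristic. When the two are added $K^2$ cancels, and
\begin{equation}\label{Xi}
\Xi=e_1+\nu(\nu-3)+\chi(E)-\Phi^2+2K\cdot\Phi .
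\end{equation}
Let $\Delta$ be the sum of the delta invariants of the singular points of $E$.
The Milnor number of each such point is at least its delta invariant. So
adjunction gives
\begin{equation}\label{chi}
\chi(E)\geq-K\cdot E-E^2+\Delta .
\end{equation}

Write $E=E'+E''$, where $E'$ is the union of the components on which
$(x_1:x_2:x_3)$ is nonconstant. Let $m$ be the coefficient of $E_i$ in $M_0$.
Near a general point of $E_i=\{u=0\}$ we have $x=u^m(\gamma(v)+O(u))$, and
\[
dx_1\wedge dx_2=\big(m\,u^{2m-1}(\gamma_1\dot\gamma_2-\gamma_2\dot\gamma_1)
+O(u^{2m})\big)\,du\wedge dv .
\]
So the coefficient of $E_i$ in $\Phi_0$ is $m-1$ if $E_i\subset E'$, and at
least $m$ otherwise. In other words $\Phi_0=M_0-E'+D$, with $D\geq0$ supported
on $E''$. Since $-M_0$ and $K$ are nef on $E$, this gives
\begin{gather}
K\cdot\Phi\geq K\cdot E'',\label{KPhi}\\
\Phi_0\cdot(\Phi_0+E')=M_0\cdot(M_0-E'+2D)-E'\cdot D+D^2\leq0 .\notag
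\end{gather}

Let $F_j$ be the total transforms of the exceptional curves of the successive
blow ups, so that $F_j\cdot F_j=-1$ and distinct $F_j$ are orthogonal. Write
$\Phi=\Phi_0+\sum\phi_jF_j$. The strict transform of $E'$ is
$\widetilde E'=E'-\sum r_jF_j$, where the $r_j$ are the multiplicities at the
centers. Since $\phi_j$ and $r_j$ are integers,
\begin{equation}\label{local}
\Phi\cdot(\Phi+\widetilde E')\leq\sum_j\phi_j(r_j-\phi_j)
\leq\sum_j\binom{r_j}{2}\leq\Delta .
\end{equation}

A component $E_i\subset E'$ maps with some degree $k_i$ onto a component of
$\cC$. Let $b_i$ be the degree of this reduced plane curve, and let
$b_i^*\leq b_i(b_i-1)$ be its class. By the expansion above, the limit tangent
planes of $Z$ along $E_i$ are spanned by $\gamma$ and $\dot\gamma$. Hence
$-M\cdot\widetilde E_i=k_ib_i$ and $-G\cdot\widetilde E_i=k_ib_i^*$. Therefore
\[
K\cdot E'=(\Phi-G+M)\cdot\widetilde E'
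=\Phi\cdot\widetilde E'+\sum k_i(b_i^*-b_i).
\]
Substitute this and \eqref{chi}, \eqref{KPhi}, \eqref{local} into \eqref{Xi}.
We obtain
\begin{equation}\label{Xi2}
\Xi\geq e_1+\nu(\nu-3)-E^2+K\cdot E''-\sum k_i(b_i^*-b_i).
\end{equation}
Put $\nu_1=\sum k_ib_i=-M\cdot\widetilde E'$. Then $\nu_1\leq-M^2=\nu$.
\smallskip

\noindent\textbf{Case 1}: $b_1=\nu$ for some component $E_1$. Then $\cC$ is
reduced and irreducible, $E'=E_1$ and $k_1=1$. Also
$-M\cdot E\geq\nu_1=\nu$, so $-E^2\geq\nu$ by the Cauchy--Schwarz inequality.
By \eqref{Xi2}, $\Xi\geq\nu(\nu-1)-b_1^*$. This is positive by Pl\"ucker's
formula, since $\cC$ is singular.
\smallskip

\noindent\textbf{Case 2}: $b_i\leq\nu-1$ for all $i$. Then
$\sum k_i(b_i^*-b_i)\leq\nu_1(\nu-3)$, and so
\[
\Xi\geq e_1+(\nu-\nu_1)(\nu-3)-E^2+K\cdot E'' .
\]
This is positive if $\nu\geq3$.

Let $\nu=2$. If $\nu_1\geq1$, the right side is at least $e_1$. If $\nu_1=0$,
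then $E''=E$ and $K\cdot E-E^2$ is a positive even number, so the right side
is again at least $e_1$. Finally $e_1>0$. Otherwise the quadratic part of $f$
would have rank at least two, so $Z$ would be of type $A_j$ and $p_g=0$.
\hfill$\Box$

\subsection{Proof of Corollary \ref{cone}}
A cone satisfies both conditions. Conversely, if the Milnor and Tjurina
numbers agree, then $f$ is weighted homogeneous in suitable coordinates
\cite{Sa1}, say of degree $1$ with weights $w_j$. The same is then true of
$f_\nu$, so
\[
\sum_j(w_j-1/\nu)\,x_j\,\partial_jf_\nu=0 .
\]
By Theorem \ref{main}, $\cC$ is smooth, so the $\partial_jf_\nu$ form a
regular sequence. If $\nu\geq3$ they have no linear syzygy. Then $w_j=1/\nu$
for all $j$, and $f=f_\nu$. If $\nu=2$ we apply the Morse lemma.
\hfill$\Box$

\end{document}
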